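\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Diff}{{\rm Diff}}
\newcommand{\WP}{{\rm WP}}
\newcommand{\Mob}{\text{\rm M\"ob}}
\newcommand{\PU}{{\rm PU}}
\newcommand{\id}{{\rm id}}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Hf}{\mathcal H^{\rm fin}}
\newcommand{\A}{\mathcal A}

\title[Weil--Petersson homeomorphisms and positive energy]
{Weil--Petersson homeomorphisms, positive energy representations, and the stress-energy tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the positive energy representations of the diffeomorphism group of the circle through two coordinates on the Weil--Petersson Teichm\"uller space: the logarithm of the derivative and the Bers embedding. We prove that every nontrivial such representation extends to the group of Weil--Petersson homeomorphisms, and that the extension is a homeomorphism onto the strong closure of the original image. This determines exactly how far the regularity of the diffeomorphisms can be lowered, a problem raised by Carpi, Del Vecchio, Iovieno and Tanimoto, and improves their Sobolev range $s>3$ to $s>3/2$. We also prove that the stress-energy tensor is essentially self-adjoint for every real test function in $H^{3/2}$, and we classify the solitons of the Virasoro nets that come from diffeomorphisms of the line.
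\end{abstract}

\maketitle

\section{Introduction}

Let $\Diff$ be the group of orientation-preserving smooth diffeomorphisms of the unit circle $\mathbb S$. A positive energy representation is a strongly continuous homomorphism $U$ from $\Diff$ to the projective unitary group $\PU(\Hi)$ of a Hilbert space such that the generator of the rotations is bounded below. (All Hilbert spaces in this paper are separable.) These representations are obtained by integrating unitary modules of the Virasoro algebra \cite{GW,TL}, and they describe the symmetry of chiral conformal field theories. Non-smooth maps appear in these theories as soon as one cuts and pastes diffeomorphisms. One therefore wants to know to which homeomorphisms $U$ can be extended.

The strongest general result known to us is due to Carpi, Del Vecchio, Iovieno and Tanimoto \cite{CDIT}. They extended $U$ continuously to the Sobolev diffeomorphisms of class $H^s$ with $s>3$, and hence to $C^4$-diffeomorphisms, and they asked how far the regularity can be lowered. For vacuum representations with integral central charge, the range $s>2$ was obtained in \cite{DIT} by using free fields. For the Fock representation of the free boson, Teichm\"uller theory gives a precise criterion: the composition operator of a quasisymmetric homeomorphism satisfies Shale's Hilbert--Schmidt condition exactly when the homeomorphism is of Weil--Petersson class (see \cite{NS,TT,HS}). These free field arguments do not cover a general central charge.

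By a theorem of Shen \cite{Sh}, the Weil--Petersson class $\WP$ consists of the absolutely continuous homeomorphisms $g$ with $\log|g'|\in H^{1/2}$. It is a topological group. Its many other descriptions are surveyed in \cite{Ma,Wa}. Our main result is that this group solves the problem for all representations at once (see Theorems \ref{extension} and \ref{closed}).

\begin{theorem}\label{main}
Every nontrivial positive energy representation $U$ extends uniquely to a continuous homomorphism $\WP\to\PU(\Hi)$. The extension is a homeomorphism of $\WP$ onto the closure of $U(\Diff)$.
\end{theorem}

Thus, for diffeomorphisms $g_j$, the sequence $U(g_j)$ converges if and only if $g_j$ converges in $\WP$. The completion of $\Diff$ defined by $U$ depends neither on the central charge nor on the lowest weights. In the classical scales of regularity, this gives the following (see Corollary \ref{scales}).

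\begin{corollary}
Every nontrivial positive energy representation extends continuously to the $H^s$-diffeomorphisms for $s>3/2$ and to the $C^{1+\alpha}$-diffeomorphisms for $\alpha>1/2$. It is not continuous on $\Diff$ for the $C^{1+1/2}$-topology.
\end{corollary}

The plan of the proof comes from the work of Wei and Matsuzaki \cite{WM1} on chord-arc curves. They describe a parametrized curve in two ways: by Bers coordinates, obtained by uniformizing its two sides simultaneously, and by the logarithm of its derivative, in which right translations become affine maps. Since the two descriptions are equivalent, each question can be treated in the one where it is simple. We apply this to the map $U$. In the logarithmic coordinate, a line segment has its velocity bounded in $H^{3/2}$, and this gives the continuity of $U$. For the inverse, we place the two vectors of a matrix coefficient on the two sides of a curve. The Bers coordinate then appears as an orthogonal projection of a unit vector, and Bessel's inequality gives the continuity of $U^{-1}$. The equivalence of the two coordinates in the Weil--Petersson setting \cite{Sh,ST,WM2} makes these estimates meet.

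We next turn to the generators. For a real function $\xi$ on $\mathbb S$, the smeared stress-energy tensor is $T(\xi)=\sum\hat\xi(n)L_n$, where the $L_n$ are the Virasoro operators. Carpi and Weiner \cite{CW} proved that $T(\xi)$ is essentially self-adjoint if $\sum|n|^{3/2}|\hat\xi(n)|<\infty$. In the Sobolev scale, this covers $H^s$ for $s>2$. On the other hand, the series defining $T(\xi)$ converges on vectors of finite energy exactly when $\xi\in H^{3/2}$. We close this gap (see Theorem \ref{esa} and Corollary \ref{flow}).

\begin{theorem}\label{main2}
For every real $\xi\in H^{3/2}$, the operator $T(\xi)$ is essentially self-adjoint on the vectors of finite energy. The unitary group it generates represents the flow of $\xi$ under the extension of $U$.
\end{theorem}

Finally, a homeomorphism $\gamma$ that is a smooth diffeomorphism away from one point $p$ acts on the observables localized away from $p$. This action is called a soliton, and one can ask whether it is implemented by a unitary operator, with no continuity requirement. It was shown in \cite{DIT} that a jump of $\gamma'$ at $p$ is an obstruction. We allow arbitrary behavior at $p$ (see Theorems \ref{covariance} and \ref{soliton}).

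\begin{theorem}\label{main3}
Every conformal net is covariant under $\WP$. In the Virasoro net of any central charge $c>0$, the soliton defined by $\gamma$ is unitarily implemented if and only if $\gamma\in\WP$.
\end{theorem}

The paper is arranged as follows. Section 2 states the known results that we use. Section 3 constructs the extension by means of the logarithmic coordinate. Section 4 identifies the Bers coordinate with matrix coefficients and completes the proof of Theorem \ref{main}. Theorem \ref{main2} is proved in Section 5, where the additional tool is the energy inequality of Fewster and Hollands \cite{FH1}. Theorem \ref{main3} is proved in Section 6 by combining the estimate of Section 4 with modular theory.

\section{Preliminaries}

\subsection{The Weil--Petersson group}
We identify functions on $\mathbb S$ with periodic functions of $\theta$, where $z=e^{i\theta}$, and put $dm=d\theta/2\pi$. The spaces $H^{1/2}$ and $H^{3/2}$ are defined by the finiteness of
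$$
\Vert u\Vert_{1/2}^2=\sum_n|n||\hat u(n)|^2,\qquad
\Vert \xi\Vert_{3/2}^2=\sum_n(1+|n|)^3|\hat \xi(n)|^2 .
$$
All homeomorphisms preserve the orientation unless they are called reflections. A homeomorphism $g$ of $\mathbb S$ has a lift $\tilde g$ with $g(e^{i\theta})=e^{i\tilde g(\theta)}$. The M\"obius group of $\mathbb S$ is denoted by $\Mob$.

\begin{definition}
$\WP$ is the set of absolutely continuous homeomorphisms $g$ of $\mathbb S$ such that $\Lambda(g)=\log\tilde g'$ belongs to $H^{1/2}$. It is given the metric $|g_1(1)-g_2(1)|+\Vert\Lambda(g_1)-\Lambda(g_2)\Vert_{1/2}$.
\end{definition}

The space $H^{1/2}$ is continuously contained in VMO. By the John--Nirenberg inequality, $u\mapsto e^u/\int e^u dm$ is therefore continuous from the real Hilbert space $H^{1/2}_{\mathbb R}/\mathbb R$ to $L^2$. Moreover, $e^u$ is an $A_2$-weight, with a uniform constant when $\Vert u\Vert_{1/2}$ is small. Hence $g\mapsto(g(1),\Lambda(g))$ identifies $\WP$ with $\mathbb S\times H^{1/2}_{\mathbb R}/\mathbb R$, and $\Diff$ is dense in $\WP$. Every $g\in\WP$ is quasisymmetric and has an absolutely continuous inverse. If $g_j\to g$ in $\WP$, then $\tilde g_j'\to\tilde g'$ in $L^2$ and $g_j\to g$ uniformly.

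Let $P_gu=u\circ g$. The next statement is known \cite{NS,TT,Sh}. We include the argument since it is usually formulated for normalized maps.

\begin{proposition}\label{group}
$(1)$ For $g\in\WP$, $P_g$ is an isomorphism of $H^{1/2}$ modulo constants. There are $\varepsilon_0,C_0>0$ such that $\Vert P_g^{\pm1}\Vert\leq C_0$ whenever $\Vert\Lambda(g)\Vert_{1/2}\leq\varepsilon_0$.
$(2)$ $\WP$ is a Polish group.
\end{proposition}

\begin{proof}
Part (1) follows from the Beurling--Ahlfors extension and the quasi-invariance of the Dirichlet integral. For (2), the chain rule gives
\begin{equation}\label{chain}
\Lambda(g\circ k)=P_k\Lambda(g)+\Lambda(k),\qquad \Lambda(k^{-1})=-P_k^{-1}\Lambda(k).
\end{equation}
So $\WP$ is a group and right translations are continuous. Let $k_j\to\id$. For smooth $u$ we have $(P_{k_j}u)'\to u'$ in $L^2$, and then (1) shows that $P_{k_j}u\to u$ for all $u\in H^{1/2}$. By \eqref{chain}, $k_j^{-1}\to\id$, and $g_jk_j\to g$ whenever $g_j\to g$. For a general limit $k_j\to k$, write $g_jk_j=g_j(k_jk^{-1})k$ and $k_j^{-1}=k^{-1}(k_jk^{-1})^{-1}$.
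\end{proof}

We use two standard facts on Polish groups (see \cite[Chapter 2]{Ga}). They are complete for the two-sided uniformity, so a continuous homomorphism from a dense subgroup of a Polish group into a Polish group extends uniquely to a continuous homomorphism on the whole group. Also, a subgroup of a Polish group that is Polish in the relative topology is closed. The group $\PU(\Hi)$, with the quotient of the strong operator topology, is Polish.

\subsection{Conformal welding and the Bers coordinate}
Let $\mathbb D$ and $\mathbb D^*$ be the interior and the exterior of $\mathbb S$ in the Riemann sphere. For a quasisymmetric homeomorphism $g$, there is a unique pair of conformal maps $f$ on $\mathbb D$ and $F$ on $\mathbb D^*$ onto the two sides of a quasicircle such that
$$
f=F\circ g\ \text{ on }\mathbb S,\qquad f(0)=0,\quad f'(0)=1,\quad F(\infty)=\infty .
$$
We call $(f,F)$ the welding pair of $g$. If $g\in\Diff$, both maps extend to smooth embeddings of the closed disks. Up to a constant factor, the first map in the welding pair of $g^{-1}$ is $1/\overline{F(1/\bar z)}$.

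With $S_f=(f''/f')'-\frac12(f''/f')^2$, we define the Bers coordinate of $g$ by
$$
\beta(g)=z^2S_f(z).
$$
It satisfies $\beta(\mu\circ g)=\beta(g)$ for $\mu\in\Mob$. Let $\mathcal B$ be the Hilbert space of holomorphic functions $q=\sum_{n\geq1}q_nz^n$ on $\mathbb D$ with
$$
\Vert q\Vert_{\mathcal B}^2=\sum_{n\geq1}n^{-3}|q_n|^2\asymp\iint_{\mathbb D}|q(z)|^2(1-|z|^2)^2dxdy<\infty .
$$
The equivalence of the two coordinates is needed only in the following topological form. Analytic forms are proved in \cite{ST,WM2}.

\begin{theorem}[\cite{Cu,TT,Sh}]\label{equivalence}
A quasisymmetric homeomorphism $g$ belongs to $\WP$ if and only if $\beta(g)\in\mathcal B$. On the set of elements of $\WP$ fixing $1$, $i$ and $-1$, the map $\beta$ is a homeomorphism onto its image in $\mathcal B$.
\end{theorem}

Consequently, $\beta$ is continuous on $\WP$, and if $\beta(g_j)\to0$, then $\mu_j\circ g_j\to\id$ for suitable $\mu_j\in\Mob$.

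The next result is used in Section 6. By the mean value inequality, its hypothesis holds whenever $z^2S_f\in\mathcal B$.

\begin{theorem}[\cite{GP}]\label{GP}
If $f$ is univalent on $\mathbb D$ and $\limsup_{|z|\to1}(1-|z|^2)^2|S_f(z)|<2$, then $f$ has a spherically continuous extension to $\overline{\mathbb D}$. If in addition $f(\mathbb D)$ is a Jordan domain, then it is a quasidisk.
\end{theorem}

\subsection{Positive energy representations}
We refer to \cite{GW,TL,Ca,CDIT} for the facts in this subsection. A positive energy representation $U$ is the integral of an orthogonal sum of irreducible unitary lowest weight modules of the Virasoro algebra
$$
[L_k,L_n]=(k-n)L_{k+n}+\frac c{12}(k^3-k)\delta_{k+n,0},\qquad \langle L_nw,w'\rangle=\langle w,L_{-n}w'\rangle .
$$
The summands have a common central charge $c$, and their lowest weights are nonnegative and differ by integers. From now on $U$ is nontrivial, which means $c>0$. Inner products are linear in the first variable.

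Let $\Pi_E$ be the spectral projection of $L_0$ for $[0,E]$. The space of vectors of finite energy is $\Hf=\bigcup_E\Pi_E\Hi$, and the space of smooth vectors is $\Hi^\infty=\bigcap_k{\rm dom}(L_0^k)$. The operator $L_n$ lowers the eigenvalue of $L_0$ by $n$, and
$$
\Vert L_nw\Vert\leq C(1+|n|)^{3/2}\Vert(1+L_0)w\Vert .
$$
For an eigenvector $w$ of $L_0$, the vectors $L_nw$ are mutually orthogonal. Since $L_0$ has finitely many distinct eigenvalues in $[0,E]$, the operator $T(\xi)=\sum\hat\xi(n)L_n$ is defined on $\Hf$ for all $\xi\in H^{3/2}$, and
\begin{equation}\label{basic}
\Vert T(\xi)\Pi_E\Vert\leq C_E\Vert\xi\Vert_{3/2}.
\end{equation}

We regard a real function $\xi$ as the vector field $\xi\,\partial_\theta$ and denote its flow by $\exp(t\xi)$. The push-forward is given by $(g_*\xi)\circ\tilde g=\tilde g'\xi$.

\begin{theorem}[\cite{GW,TL,FH1}]\label{integration}
For smooth real $\xi$, the operator $T(\xi)$ is essentially self-adjoint on $\Hf$, and $e^{iT(\xi)}$ represents $U(\exp\xi)$. If a unitary operator $W$ represents $U(g)$ for $g\in\Diff$, then $W\Hi^\infty=\Hi^\infty$, and on this space
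\begin{equation}\label{law}
WT(\eta)W^*=T(g_*\eta)+\frac c{12}\int_{\mathbb S}z^2S_g(z)\,\eta\,dm
\end{equation}
for all smooth $\eta$. Here $S_g$ is taken in the variable $z$, so that $z^2S_g=\frac12(1-(\tilde g')^2)-S_{\tilde g}$.
\end{theorem}

\section{The logarithmic coordinate and extension of representations}

We join a diffeomorphism to the identity by a line segment in the coordinate $\Lambda$. Because right translations are affine in this coordinate, the velocity field of the segment can be computed and estimated directly.

\begin{proposition}\label{segment}
Let $g\in\Diff$ satisfy $g(1)=1$ and $\Vert\Lambda(g)\Vert_{1/2}\leq\varepsilon_0$. Then $U(g)$ has a representative $W$ such that
$$
\Vert(W-1)\Pi_E\Vert\leq C'_E\Vert\Lambda(g)\Vert_{1/2}
$$
for every $E$, where $C'_E$ does not depend on $g$.
\end{proposition}

\begin{proof}
Put $u=\Lambda(g)$ and $\lambda(t)=\log\int e^{tu}dm$. For $0\leq t\leq1$, define $g_t\in\Diff$ by
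$$
\tilde g_t(\theta)=\int_0^\theta e^{tu(x)-\lambda(t)}dx .
$$
This is a smooth path from $\id$ to $g$. Its velocity field $\xi_t=(\partial_t\tilde g_t)\circ\tilde g_t^{-1}$ satisfies
$$
\xi_t(0)=0,\qquad \xi_t'=P_{g_t}^{-1}u-\lambda'(t).
$$
Proposition \ref{group} gives $\sum|n|^3|\hat\xi_t(n)|^2=\Vert\xi_t'\Vert_{1/2}^2\leq C_0^2\Vert u\Vert_{1/2}^2$. The condition $\xi_t(0)=0$ bounds $|\hat\xi_t(0)|$ by $\sum_{n\neq0}|\hat\xi_t(n)|$. Hence $\Vert\xi_t\Vert_{3/2}\leq C\Vert u\Vert_{1/2}$ with an absolute constant $C$.

Since $\xi_t$ is smooth in both variables, the compositions
$$
\exp(N^{-1}\xi_{(N-1)/N})\circ\cdots\circ\exp(N^{-1}\xi_{1/N})\circ\exp(N^{-1}\xi_0)
$$
converge to $g$ in the $C^\infty$-topology as $N\to\infty$. Let $W_N$ be the corresponding product of the operators $e^{iT(\xi_{j/N})/N}$. The classes of $W_N$ converge to $U(g)$. As the group of phases is compact, a subsequence of $W_N$ converges strongly to a representative $W$ of $U(g)$.

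For unitary operators $A$ and $B$, we have $\Vert(AB-1)w\Vert\leq\Vert(A-1)w\Vert+\Vert(B-1)w\Vert$. Together with \eqref{basic}, this yields
$$
\Vert(W_N-1)w\Vert\leq\frac1N\sum_{j=0}^{N-1}\Vert T(\xi_{j/N})w\Vert\leq CC_E\Vert u\Vert_{1/2}\Vert w\Vert
$$
for $w\in\Pi_E\Hi$. The estimate passes to $W$.
\end{proof}

\begin{theorem}\label{extension}
$U$ extends uniquely to a continuous homomorphism $\WP\to\PU(\Hi)$.
\end{theorem}

\begin{proof}
Let $g_j\in\Diff$ tend to $\id$ in $\WP$. Write $g_j=\rho_j\circ k_j$, where $\rho_j$ is a rotation and $k_j(1)=1$. Then $\rho_j\to\id$ smoothly and $\Lambda(k_j)=\Lambda(g_j)$. Since $\Hf$ is dense, Proposition \ref{segment} shows that $U(k_j)\to1$, and so $U(g_j)\to1$. Thus $U$ is continuous on the dense subgroup $\Diff$ of the Polish group $\WP$, and it extends.
\end{proof}

The extension is again denoted by $U$.

\section{The Bers coordinate and matrix coefficients}

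Fix a unit lowest weight vector $v\in\Hi$. Thus $L_0v=hv$ with $h\geq0$, and $L_nv=0$ for $n>0$. The vectors $v,L_{-1}v,L_{-2}v,\ldots$ are mutually orthogonal, and
$$
d_n=\Vert L_{-n}v\Vert^2=2hn+\frac c{12}(n^3-n)\qquad(n\geq1).
$$
For $g\in\Diff$ with welding pair $(f,F)$, we put
$$
q(g)=\sum_{n\geq1}q_n(g)z^n=\frac c{12}\beta(g)+h\left(\Big(\frac{zf'(z)}{f(z)}\Big)^2-1\right).
$$

The following formula is a form of the conformal Ward identity, and it is not new. The function $q(g)$ occurs in the realization of Virasoro modules on univalent functions \cite{KY,Ne}, and a welding argument for the vacuum is given in \cite{FH2}. We prove it in the form we need.

\begin{proposition}\label{ward}
If $W$ represents $U(g)$ for $g\in\Diff$, then
$$
\langle WL_{-n}v,v\rangle=q_n(g)\,\langle Wv,v\rangle\qquad(n\geq1).
$$
\end{proposition}

\begin{proof}
Put $a=\langle Wv,v\rangle$ and
$$
A_+(z)=\sum_{n\geq0}\langle WL_{-n}v,v\rangle z^n,\qquad
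A_-(z)=\sum_{n\geq0}\langle Wv,L_{-n}v\rangle z^{-n}.
$$
The coefficients decay rapidly because $Wv$ and $W^*v$ are smooth vectors. So $A_+$ and $A_-$ are holomorphic on $\mathbb D$ and $\mathbb D^*$ respectively and smooth up to $\mathbb S$, and $A_+(0)=ha$. For smooth $\eta$,
$$
\langle WT(\eta)v,v\rangle=\int\eta A_+\,dm,\qquad \langle T(\eta)Wv,v\rangle=\int\eta A_-\,dm .
$$
We apply \eqref{law} to $Wv$ and pair with $v$. After a change of variable in the term containing $g_*\eta$, we obtain
$$
A_+=(A_-\circ g)(\tilde g')^2+\frac{ca}{12}z^2S_g\quad\text{on }\mathbb S .
$$
Here $\tilde g'=zg'(z)/g(z)$. Also $S_f=(S_F\circ g)(g')^2+S_g$, because $f=F\circ g$. Therefore the functions
$$
\psi_+=z^{-2}A_+-\frac{ca}{12}S_f,\qquad \psi_-=z^{-2}A_--\frac{ca}{12}S_F
$$
satisfy $\psi_+=(\psi_-\circ g)(g')^2$ on $\mathbb S$.

This says that the quadratic differentials $f_*(\psi_+dz^2)$ and $F_*(\psi_-dz^2)$ agree along the smooth curve $f(\mathbb S)$. By Morera's theorem, they form a single holomorphic differential $\psi(\zeta)d\zeta^2$ on $\mathbb C\setminus\{0\}$. The function $\zeta^2\psi(\zeta)$ is bounded near $\infty$ and tends to $ha$ at $0$, so it is the constant $ha$. Pulling back by $f$ gives $\psi_+=ha(f'/f)^2$, that is, $A_+=a(h+q(g))$.
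\end{proof}

The number $|\langle Wv,v\rangle|$ does not depend on the representative $W$ of $U(g)$. We denote it by $a(g)$. By Theorem \ref{extension}, it is a continuous function on $\WP$.

\begin{corollary}\label{bessel}
For $g\in\Diff$,
$$
a(g)^2\left(1+\frac{\Vert q(g)\Vert_{\mathcal B}^2}{2h+c/12}\right)\leq1 .
$$
If $h=0$, then $a(g)^2\big(1+\frac c{12}\Vert\beta(g)\Vert_{\mathcal B}^2\big)\leq1$ for all $g\in\WP$.
\end{corollary}

\begin{proof}
Apply Bessel's inequality to the unit vector $W^*v$ and the orthogonal system formed by $v$ and the $L_{-n}v$. By Proposition \ref{ward},
$$
a(g)^2\Big(1+\sum_{d_n>0}|q_n(g)|^2/d_n\Big)\leq1 .
$$
We have $d_n\leq(2h+c/12)n^3$. The only case with $d_n=0$ is $h=0$, $n=1$, and then $q_1(g)=0$. This proves the first inequality. For $h=0$ it is the second one, which extends to $\WP$ by the continuity of $a$ and $\beta$.
\end{proof}

When $h>0$, we must still pass from $q(g)$ to $\beta(g)$. For this we use the logarithm of the derivative of $f$ in the variable $\log z$ as a holomorphic coordinate.

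\begin{lemma}\label{inverse}
If $g_j\in\Diff$ and $q(g_j)\to0$ in $\mathcal B$, then $\beta(g_j)\to0$ in $\mathcal B$.
\end{lemma}

\begin{proof}
We may assume that $h>0$. Put $D=z\,d/dz$, and for a power series $\phi=\sum_{n\geq1}\phi_nz^n$ define
$$
\Sigma(\phi)=D^2\phi-\tfrac12(D\phi)^2-\tfrac12(e^{2\phi}-1),\qquad
Q(\phi)=\frac c{12}\Sigma(\phi)+h(e^{2\phi}-1).
$$
For $\phi=\log(zf'/f)$, the chain rule for the Schwarzian derivative gives $\Sigma(\phi)=\beta(g)$ and $Q(\phi)=q(g)$.

Let $\mathcal D$ be the Dirichlet space of those $\phi$ with $\Vert\phi\Vert_{\mathcal D}^2=\sum n|\phi_n|^2<\infty$. We claim that $\Sigma$ and $Q$ are holomorphic maps $\mathcal D\to\mathcal B$. The term $D^2$ is an isometry. The term $(D\phi)^2$ is a bounded quadratic map, since $(1-|z|^2)|\phi'(z)|\leq\Vert\phi\Vert_{\mathcal D}$ and $\iint|\phi'|^2=\pi\Vert\phi\Vert_{\mathcal D}^2$. Finally, $|\phi(z)|^2\leq\Vert\phi\Vert_{\mathcal D}^2\log\frac1{1-|z|^2}$ implies
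$$
(1-|z|^2)|e^{2\phi(z)}|\leq \exp\Vert\phi\Vert_{\mathcal D}^2 .
$$
So $\phi\mapsto e^{2\phi}-1\in\mathcal B$ is bounded on bounded sets. Its Taylor coefficients are polynomials in the $\phi_n$, and hence it is holomorphic. This proves the claim.

The coefficient of $z^n$ in $Q(\phi)$ is $(d_n/n)\phi_n$ plus a polynomial in $\phi_1,\ldots,\phi_{n-1}$ without constant or linear terms. Since $h>0$, we have $d_n\asymp n^3$ for $n\geq1$. It follows that $Q$ is injective on formal power series, and that its derivative at $0$ is an isomorphism $\mathcal D\to\mathcal B$.

By the inverse function theorem, for large $j$ there are $\phi^j\in\mathcal D$ with $Q(\phi^j)=q(g_j)$ and $\phi^j\to0$. By the formal injectivity, $\phi^j=\log(zf_j'/f_j)$ for the welding pair $(f_j,F_j)$ of $g_j$. Hence $\beta(g_j)=\Sigma(\phi^j)\to0$.
\end{proof}

We can now complete the proof of Theorem \ref{main}.

\begin{theorem}\label{closed}
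$U:\WP\to\PU(\Hi)$ is a homeomorphism onto the closure of $U(\Diff)$.
\end{theorem}

\begin{proof}
We show that $U(g_j)\to1$ implies $g_j\to\id$. Since $U$ is continuous and $\Diff$ is dense, it suffices to do this for $g_j\in\Diff$. We have $a(g_j)\to1$, so Corollary \ref{bessel} and Lemma \ref{inverse} give $\beta(g_j)\to0$. By Theorem \ref{equivalence}, there are $\mu_j\in\Mob$ with $\mu_j\circ g_j\to\id$. Then
$$
U(\mu_j)=U(\mu_j\circ g_j)U(g_j)^{-1}\to1,
$$
and it remains to prove that $\mu_j\to\id$.

Choose a unit vector $w$ with $L_1w=0$ and $L_0w=\kappa w$ for some $\kappa>0$. We can take $w=v$ if $h>0$, and a multiple of $L_{-2}v$ if $h=0$. The standard formula for lowest weight representations of the M\"obius group reads
$$
|\langle U(\mu)w,w\rangle|=(1-|\mu(0)|^2)^\kappa .
$$
Hence $\mu_j(0)\to0$. So the sequence $\mu_j$ is relatively compact in $\Mob$, and each limit point is a rotation by an angle $t$ for which $e^{itL_0}$ is scalar. Since $L_{-2}v$ and $L_{-3}v$ are nonzero, this forces $e^{it}=1$. Thus $\mu_j\to\id$.

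It follows that $U$ is injective and is a homeomorphism onto its image. The image is then a Polish subgroup of $\PU(\Hi)$, and so it is closed. It contains $U(\Diff)$ as a dense subset.
\end{proof}

\begin{corollary}\label{scales}
$U$ extends continuously to the $H^s$-diffeomorphisms for $s>3/2$ and to the $C^{1+\alpha}$-diffeomorphisms for $\alpha>1/2$. It is not continuous on $\Diff$ for the $C^{1+1/2}$-topology.
\end{corollary}

\begin{proof}
In the stated ranges, $H^{s-1}$ and $C^\alpha$ are Banach algebras of continuous functions, continuously contained in $H^{1/2}$, and the logarithm is continuous on their strictly positive elements. So these groups are continuously contained in $\WP$.

For the last assertion, take $g_N\in\Diff$ fixing $1$ such that, up to an additive constant,
$$
\Lambda(g_N)=N^{-1/2}\sum_{k=1}^N2^{-k/2}\cos(2^k\theta).
$$
This lacunary sum has $C^{1/2}$-norm $O(N^{-1/2})$, so $g_N\to\id$ in $C^{1+1/2}$. But $\Vert\Lambda(g_N)\Vert_{1/2}^2=1/2$, and by Theorem \ref{closed} $U(g_N)$ does not tend to $1$.
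\end{proof}

\begin{remark}
The same sequence shows that $U$ is not continuous for the BMO topology on strongly quasisymmetric homeomorphisms considered in \cite{WM1}.
\end{remark}

\section{Self-adjointness of the stress-energy tensor}

If $w$ is an eigenvector of $L_0$ and $n>0$, then $\Vert L_{-n}w\Vert^2\geq\frac c{12}(n^3-n)\Vert w\Vert^2$. So for real $\xi$, the series $T(\xi)w$ converges only if $\xi\in H^{3/2}$. We prove essential self-adjointness under this necessary condition.

As in \cite{CW}, we estimate commutators with functions of $L_0$. Adding up the norms of the individual modes loses too much, so we estimate whole trigonometric polynomials at once. Inequality \eqref{qei} below and its proof are the circle version of the energy inequality of \cite{FH1}. In this section, $C$ denotes constants depending only on $c$ and on a fixed cutoff function.

\begin{lemma}\label{block}
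For a real trigonometric polynomial $\rho$ and $E\geq1$,
$$
\Vert\Pi_ET(\rho)\Pi_E\Vert\leq C\big(E\Vert\rho\Vert_{L^\infty}+E^{1/2}\Vert\rho'\Vert_{L^2}\big).
$$
\end{lemma}

\begin{proof}
Let $\sigma>0$ be smooth, put $\kappa=(\int\sigma^{-1}dm)^{-1}$, and take $g\in\Diff$ with $\tilde g'=\kappa/\sigma$. Then $g_*\sigma=\kappa$ and $S_{\tilde g}=-\sigma''/\sigma+\frac12(\sigma'/\sigma)^2$. Formula \eqref{law} becomes
$$
WT(\sigma)W^*=\kappa L_0+\frac c{24}\left(\int\sigma\,dm-\kappa-\int\frac{(\sigma')^2}{\sigma}dm\right).
$$
Since $L_0\geq0$ and $\kappa\leq\int\sigma\,dm$, we have
\begin{equation}\label{qei}
T(\sigma)\geq-\frac c{24}\int\frac{(\sigma')^2}\sigma\,dm\quad\text{on }\Hi^\infty .
\end{equation}
For $\rho\neq0$, we apply this to $\sigma=M\mp\rho$ with $M=2\Vert\rho\Vert_{L^\infty}+E^{-1/2}\Vert\rho'\Vert_{L^2}$. As $\sigma\geq M/2$, we obtain
$$
\pm T(\rho)\leq ML_0+\frac c{12M}\Vert\rho'\Vert_{L^2}^2\leq ML_0+\frac c{12}E^{1/2}\Vert\rho'\Vert_{L^2}.
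$$
Compression by $\Pi_E$ gives the statement.
\end{proof}

\begin{lemma}\label{tail}
Let $E=2^j$ with $j\geq1$. If $\zeta\in H^{3/2}$ is real and $\hat\zeta(n)=0$ for $|n|<E/2$, then $\Vert T(\zeta)\Pi_{2E}\Vert\leq C\Vert\zeta\Vert_{3/2}$.
\end{lemma}

\begin{proof}
Write $\zeta=\sum_{k\geq j-1}\zeta_k$, where $\zeta_k$ consists of the modes $2^k\leq|n|<2^{k+1}$. By the Cauchy--Schwarz inequality,
$$
2^k\Vert\zeta_k\Vert_{L^\infty}+2^{k/2}\Vert\zeta_k'\Vert_{L^2}\leq C\Vert\zeta_k\Vert_{3/2}.
$$
The operator $T(\zeta_k)\Pi_{2E}$ involves only energies at most $6\cdot2^k$. So Lemma \ref{block} bounds its norm by $C\Vert\zeta_k\Vert_{3/2}$. This takes care of the three terms with $k\leq j+1$.

For $k\geq j+2$, the positive modes of $\zeta_k$ annihilate $\Pi_{2E}\Hi$, and the range of $T(\zeta_k)\Pi_{2E}$ has energies in $[2^k,2^{k+2})$. These ranges are mutually orthogonal for $k$ of a fixed parity. Hence the sum over such $k$ has norm at most $C(\sum_k\Vert\zeta_k\Vert_{3/2}^2)^{1/2}$.
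\end{proof}

\begin{theorem}\label{esa}
For every real $\xi\in H^{3/2}$, $T(\xi)$ is essentially self-adjoint on $\Hf$.
\end{theorem}

\begin{proof}
The operator is symmetric, so we have to show that $T(\xi)^*\psi=\pm i\psi$ implies $\psi=0$. Fix $\chi\in C_c^\infty(\mathbb R)$ with $0\leq\chi\leq1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $E=2^j$, put $X_j=\chi(L_0/E)$. Since $X_j\psi\in\Hf$, the equation for $\psi$ gives
\begin{equation}\label{defect}
\langle X_j\psi,\psi\rangle=|{\rm Im}\,\langle T(\xi)X_j\psi,\psi\rangle| .
\end{equation}
The left side tends to $\Vert\psi\Vert^2$ as $j\to\infty$.

Write $\xi=\eta+\zeta$, where $\eta$ consists of the modes $|n|<E/2$. By Lemma \ref{tail}, the contribution of $\zeta$ to \eqref{defect} is at most $C\Vert\zeta\Vert_{3/2}\Vert\psi\Vert^2$, which tends to $0$.

For $\eta$, we have $T(\eta)X_j=AX_j$ with the bounded self-adjoint operator $A=\Pi_{3E}T(\eta)\Pi_{3E}$. So its contribution is at most $\frac12|\langle[A,X_j]\psi,\psi\rangle|$. Expressing $\chi$ as a Fourier integral and using $\Vert[A,e^{itL_0}]\Vert\leq|t|\,\Vert[A,L_0]\Vert$, we obtain
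$$
\Vert[A,X_j]\Vert\leq CE^{-1}\Vert[A,L_0]\Vert .
$$
Now $[L_0,A]=i\,\Pi_{3E}T(\eta')\Pi_{3E}$, and
$$
\Vert\eta'\Vert_{L^\infty}\leq\sum_{0<|n|<E}|n||\hat\xi(n)|\leq C\sqrt j\,\Vert\xi\Vert_{3/2},\qquad
\Vert\eta''\Vert_{L^2}\leq E^{1/2}\Vert\xi\Vert_{3/2}.
$$
Hence Lemma \ref{block} gives $\Vert[A,X_j]\Vert\leq C\sqrt j\,\Vert\xi\Vert_{3/2}$.

The commutator $[A,X_j]$ connects two eigenvalues $e_1,e_2$ of $L_0$ only if $|e_1-e_2|<E/2$ and $\chi(e_1/E)\neq\chi(e_2/E)$. Both of them then lie in $(E/2,5E/2)$. Let $\psi_j$ be the spectral component of $\psi$ for this interval. We have proved that
$$
\Vert\psi\Vert^2\leq C\Vert\xi\Vert_{3/2}\,\liminf_{j\to\infty}\sqrt j\,\Vert\psi_j\Vert^2 .
$$
These intervals have bounded overlap, so $\sum_j\Vert\psi_j\Vert^2<\infty$. Since $\sum j^{-1/2}=\infty$, the lower limit is $0$.
\end{proof}

We denote the closure of $T(\xi)$ by the same symbol. A function in $H^{3/2}$ has modulus of continuity $O(\delta\sqrt{\log(1/\delta)})$. By Osgood's criterion, a real $\xi\in H^{3/2}$ has a unique flow $\exp(t\xi)$, and this flow is the limit of the flows of any smooth fields converging uniformly to $\xi$.

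\begin{corollary}\label{flow}
For real $\xi\in H^{3/2}$ and $t\in\mathbb R$, we have $\exp(t\xi)\in\WP$, and $e^{itT(\xi)}$ represents $U(\exp t\xi)$. The map $\xi\mapsto e^{iT(\xi)}$ is strongly continuous on $H^{3/2}_{\mathbb R}$.
\end{corollary}

\begin{proof}
If $\xi_k\to\xi$ in $H^{3/2}_{\mathbb R}$, then $T(\xi_k)\to T(\xi)$ pointwise on the common core $\Hf$ by \eqref{basic}. Hence $e^{itT(\xi_k)}\to e^{itT(\xi)}$ strongly \cite[Theorems VIII.21 and VIII.25]{RS}. Now take $\xi_k$ smooth. By Theorem \ref{closed}, $\exp(t\xi_k)$ converges in $\WP$ to some $g$, and $e^{itT(\xi)}$ represents $U(g)$. Convergence in $\WP$ is uniform, so $g=\exp(t\xi)$.
\end{proof}

\begin{remark}
That $H^{3/2}$ vector fields have their flows in $\WP$ is already known (see \cite{Sh,ST}). Here it is recovered from the representation.
\end{remark}

\section{Conformal nets and solitons}

A conformal net assigns a von Neumann algebra $\A(I)$ on $\Hi$ to each open, non-dense arc $I\subset\mathbb S$, and it carries a positive energy representation $U$ and a M\"obius invariant unit vector $\Omega$. We refer to \cite{CKLW} for the axioms and use the following properties. The algebra $\A(I)$ increases with $I$ and is generated by the $\A(I_0)$ with $\overline{I_0}\subset I$. For $g\in\Diff$, we have $U(g)\A(I)U(g)^*=\A(g(I))$, and $U(g)$ commutes with $\A(I)$ if $g$ is the identity on $I$.

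Let $r(z)=\bar z$, and let $I_+$ be the upper half circle.

\begin{lemma}\label{approx}
Let $g\in\WP$.
$(1)$ If $g$ is the identity on $I$ and $\overline{I_0}\subset I$, then $g$ is a limit of elements of $\Diff$ that are the identity on $I_0$.
$(2)$ If $g$ commutes with $r$ and fixes $\pm1$, then $g$ is a limit of elements of $\Diff$ that commute with $r$ and are the identity near $\pm1$.
\end{lemma}

\begin{proof}
We approximate $\Lambda(g)$ in $H^{1/2}$ and in $L^2$ by smooth real functions $u_k$. In case (1), mollification gives $u_k$ vanishing on $I_0$. In case (2), we can take $u_k$ even and vanishing near $0$ and $\pi$, because no nonzero distribution in $H^{-1/2}$ has finite support.

Fix a smooth function $b\geq0$, not identically zero, with the same vanishing and symmetry properties. Since $\int e^{u_k}dm\to1$, there are $t_k\to0$ with $\int e^{u_k+t_kb}dm=1$ for large $k$. Take the diffeomorphism whose lift has derivative $e^{u_k+t_kb}$ and which fixes a point of $I_0$ in case (1), or the point $1$ in case (2).
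\end{proof}

\begin{theorem}\label{covariance}
Let $\A$ be a conformal net and $g\in\WP$. Then $U(g)\A(I)U(g)^*=\A(g(I))$ for every $I$. If $g$ is the identity on $I$, then $U(g)$ commutes with $\A(I)$.
\end{theorem}

\begin{proof}
Let $\overline{I_0}\subset I$ and take $g_k\in\Diff$ converging to $g$. We can choose representatives of $U(g_k)$ converging strongly to a representative of $U(g)$. For large $k$ we have $g_k(I_0)\subset g(I)$, and so $U(g)\A(I_0)U(g)^*\subset\A(g(I))$. This gives one inclusion, and the other follows by using $g^{-1}$. The second assertion follows in the same way from Lemma \ref{approx} (1).
\end{proof}

\begin{definition}
Let $\gamma$ be a homeomorphism of $\mathbb S$ that is a smooth diffeomorphism on $\mathbb S\setminus\{p\}$. For an arc $I$ with $p\notin\overline I$ and $x\in\A(I)$, put $\sigma_\gamma(x)=U(g)xU(g)^*$, where $g\in\Diff$ agrees with $\gamma$ on $I$. This does not depend on the choice of $g$. We say that the soliton $\sigma_\gamma$ is {\it implemented} if there is a unitary operator $Y$ with $\sigma_\gamma(x)=YxY^*$ for all such $I$ and $x$.
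\end{definition}

By Theorem \ref{covariance}, any $g\in\WP$ that agrees with $\gamma$ on $I$ can be used in this definition. In particular, $\sigma_\gamma$ is implemented in every conformal net if $\gamma\in\WP$. We prove the converse only for the Virasoro nets. There, $U$ is the irreducible representation with $h=0$ and $v=\Omega$, and $\A(I)$ is generated by the representatives of $U(k)$ with $k\in\Diff$ supported in $I$.

Two facts from modular theory are needed. First, $\Omega$ is cyclic and separating for $\A(I)$, and the modular conjugation $J_I$ of the upper half circle $I=I_+$ satisfies $J_{I}U(k)J_{I}=U(rkr)$ for $k\in\Diff$ (see \cite{BGL,CW,CKLW}). Second, let $\mathcal P_I$ be the natural cone, that is, the closure of $\{xJ_IxJ_I\Omega\mid x\in\A(I)\}$. Write $\omega_\psi(x)=\langle x\psi,\psi\rangle$. For $\psi_1,\psi_2\in\mathcal P_I$, we have $\langle\psi_1,\psi_2\rangle\geq0$ and Araki's inequality \cite{Ar}
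\begin{equation}\label{araki}
\Vert\psi_1-\psi_2\Vert^2\leq\Vert(\omega_{\psi_1}-\omega_{\psi_2})|_{\A(I)}\Vert .
\end{equation}

\begin{proposition}\label{double}
Suppose that $Y$ implements $\sigma_\gamma$ in a Virasoro net, and put $\delta=|\langle Y\Omega,\Omega\rangle|$. For every arc $I$ with $p\notin\overline I$, there is $g_I\in\WP$ that agrees with $\gamma$ on $I$ and satisfies $a(g_I)\geq\delta^2/2$.
\end{proposition}

\begin{proof}
Choose $\mu_1,\mu_2\in\Mob$ mapping $I_+$ onto $I$ and $\gamma(I)$ respectively. Let $\hat g$ be the homeomorphism that equals $\mu_2^{-1}\gamma\mu_1$ on $I_+$ and commutes with $r$. Its lift has a positive Lipschitz derivative, so $\hat g\in\WP$. We set $g_I=\mu_2\hat g\mu_1^{-1}$.

By Lemma \ref{approx} (2), $\hat g^{-1}$ is a limit of maps $k\circ rkr$ with $k\in\Diff$ supported in $I_+$. The image of such a map under $U$ is represented by $xJ_{I_+}xJ_{I_+}$ with a unitary $x\in\A(I_+)$. Since the cone is closed, $U(\hat g^{-1})\Omega$ lies in $\mathcal P_{I_+}$ up to a phase. M\"obius transformations fix $\Omega$, and $U(\mu_1)$ carries $\mathcal P_{I_+}$ to $\mathcal P_I$. Hence $U(g_I)$ has a representative $W$ with $W^*\Omega\in\mathcal P_I$.

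For $x\in\A(I)$ we have $WxW^*=YxY^*$. So $W^*\Omega$ and $Y^*\Omega$ define the same state on $\A(I)$. On the algebra of all bounded operators, the states of $Y^*\Omega$ and $\Omega$ are at distance $2\sqrt{1-\delta^2}$. By \eqref{araki},
$$
2-2a(g_I)=\Vert W^*\Omega-\Omega\Vert^2\leq2\sqrt{1-\delta^2}\leq2-\delta^2 . \qedhere
$$
\end{proof}

\begin{theorem}\label{soliton}
In a Virasoro net with $c>0$, the soliton $\sigma_\gamma$ is implemented if and only if $\gamma\in\WP$. Two solitons $\sigma_{\gamma_1}$ and $\sigma_{\gamma_2}$ with the same point $p$ are unitarily equivalent if and only if $\gamma_2\circ\gamma_1^{-1}\in\WP$.
\end{theorem}

\begin{proof}
A unitary operator intertwines $\sigma_{\gamma_1}$ with $\sigma_{\gamma_2}$ exactly when it implements the soliton of $\gamma_2\circ\gamma_1^{-1}$ at the point $\gamma_1(p)$. So it remains to show that $\gamma\in\WP$ if some $Y$ implements $\sigma_\gamma$. By irreducibility, there is $k\in\Diff$ with $\langle U(k)Y\Omega,\Omega\rangle\neq0$. Replacing $\gamma$ by $k\circ\gamma$, we may assume that $\delta>0$.

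Let $I_j$ be arcs increasing to $\mathbb S\setminus\{p\}$ with $p\notin\overline{I_j}$. Let $g_j=g_{I_j}$ be given by Proposition \ref{double}, and let $(f_j,F_j)$ be its welding pair. Since $a(g_j^{-1})=a(g_j)\geq\delta^2/2$, Corollary \ref{bessel} shows that
\begin{equation}\label{bounded}
\sup_j\big(\Vert\beta(g_j)\Vert_{\mathcal B}+\Vert\beta(g_j^{-1})\Vert_{\mathcal B}\big)<\infty .
\end{equation}

Let $R_j$ be the surface obtained from $\mathbb D\cup I_j$ and $\mathbb D^*\cup\gamma(I_j)$ by identifying $z\in I_j$ with $\gamma(z)$. The pair $(f_j,F_j)$ defines a homeomorphism $\Theta_j$ of $R_j$ onto a domain in the sphere. For $l>j$, the map $\Theta_l\circ\Theta_j^{-1}$ is conformal off a quasicircle, and hence conformal. Thus $R=\bigcup R_j$ is a Riemann surface, and each $\Theta_j$ is univalent on $R_j$. By the normalization of the welding pairs and Koebe's distortion theorem, a subsequence converges locally uniformly to a univalent map $\Theta$ of $R$ into the sphere. Let $f$ and $F$ be its restrictions to the two disks.

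By \eqref{bounded} and Fatou's lemma, $z^2S_f\in\mathcal B$, and the same holds for the reflection of $F$. By Theorem \ref{GP}, $f$ and $F$ extend continuously to the closed disks. The relation $f=F\circ\gamma$ holds on $\mathbb S\setminus\{p\}$, and hence on $\mathbb S$.

As $z\to p$ in $\mathbb D$, the point $z$ leaves every compact subset of $R$. Since $\Theta$ is a homeomorphism onto an open set, $f(p)\notin\Theta(R)$. So $f$ is injective on $\overline{\mathbb D}$, and $f$ and $F$ map onto the two sides of the Jordan curve $f(\mathbb S)$. By Theorem \ref{GP}, this curve is a quasicircle. Therefore $\gamma=F^{-1}\circ f$ is quasisymmetric and $\beta(\gamma)=z^2S_f\in\mathcal B$. Theorem \ref{equivalence} gives $\gamma\in\WP$.
\end{proof}

\begin{remark}
Continuity of the derivative at $p=1$ is neither sufficient nor necessary for implementation. Suppose that near $\theta=0$ the function $\Lambda(\gamma)$ equals $(\log(1/\theta))^{-1/2}$ for $\theta>0$ and $0$ for $\theta\leq0$. Then $\gamma$ is a $C^1$-diffeomorphism, but $\Lambda(\gamma)\notin H^{1/2}$ because $\int_0\Lambda(\gamma)^2\,d\theta/\theta=\infty$. So $\sigma_\gamma$ is not implemented. If instead $\Lambda(\gamma)=\log\log(1/|\theta|)$ near $0$, then the derivative is unbounded, but $\gamma\in\WP$ and $\sigma_\gamma$ is implemented.
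\end{remark}

\end{document}
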